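\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newcommand\FF{\mathbb F}
\newcommand\Fbar{\overline{\mathbb F}_p}
\newcommand\Ga{\mathbb G_a}
\newcommand\hd[1]{\partial^{(#1)}}
\newcommand\sep{\mathrm{sep}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{The Mordell--Lang theorem for $t$-modules\\ of special characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

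\begin{abstract}
We prove the Mordell--Lang theorem for all $t$-modules of special characteristic, of any dimension and abelian or not. An irreducible subvariety that meets a finitely generated submodule in a dense set comes, modulo its stabilizer and up to isogeny and translation, from a variety over a finite field. If the $t$-module has no isotrivial subquotient, every such intersection is a finite union of cosets, and the number of cosets is bounded uniformly. The central step is that the hyperderivatives of a generic point have bounded degree of inseparability once the stabilizer has been divided out.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A guiding principle in the arithmetic of Anderson's $t$-modules \cite{And} is that algebraic relations should be explained by the module structure. For periods, this is made precise by the theorem of Papanikolas \cite{Pap}. Maurischat \cite{Mau} used hyperderivatives to bring all period coordinates within the reach of that theorem, and he set up much of his theory for arbitrary $t$-modules, including non-abelian ones. For the points of a finitely generated submodule, the same principle is the Mordell--Lang problem, which Denis \cite{Den} raised for Drinfeld modules.

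In this article, we use hyperderivatives to solve the Mordell--Lang problem for arbitrary $t$-modules of special characteristic. The closest earlier result concerns powers of a single Drinfeld module. Here and below, $K_0$ is a finitely generated field of characteristic $p$.

\begin{thm}[Ghioca \cite{Gh1}]\label{thm:ghioca}
Let $D$ be a Drinfeld module of special characteristic over $K_0$ which is not isomorphic over $\bar K_0$ to one defined over a finite field. If $\Gamma\subseteq D^N(K_0)$ is a finitely generated submodule and $V\subseteq D^N$ is a closed subvariety, then $V\cap\Gamma$ is a finite union of cosets of subgroups of $\Gamma$.
\end{thm}

For modules defined over a finite field, this conclusion fails because of Frobenius orbits (Example~\ref{ex:frob}). The intersections in that case are described in \cite{Gh2}, following Moosa and Scanlon \cite{MS}. A $t$-module of higher dimension need not be built from Drinfeld modules, and it can combine isotrivial and non-isotrivial pieces in non-split extensions. A general theorem must therefore take the shape of Hrushovski's theorem for semiabelian varieties \cite{Hru}.

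\medskip

We fix some terminology. By a \emph{$t$-module} we mean a group $E\cong\Ga^N$ with an arbitrary endomorphism $\phi_t$, and we put $\phi_a=a(\phi_t)$ for $a\in\FF_p[t]$. It has \emph{special characteristic} if the differential $d\phi_a$ vanishes for some $a\neq0$. This covers Anderson $A$-modules of special characteristic for every coefficient ring $A$, as well as products of such modules with different characteristics.

\begin{defn}\label{def:special}
Let $k\subseteq F$ be algebraically closed fields, and let $E$ be a $t$-module over $F$.
\begin{enumerate}
\item An irreducible closed subvariety $V\subseteq E$ is \emph{$k$-special} if, as a set,
\[ V=h^{-1}\bigl(\gamma+\lambda(V_0)\bigr). \]
Here $h:E\to\Ga^{n}$ is a surjective homomorphism, $\lambda:\Ga^m\to\Ga^n$ is a homomorphism with finite kernel, $\gamma\in F^n$, and $V_0\subseteq\Ga^m$ is a closed subvariety defined over $k$.
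\item $E$ has a \emph{$k$-isotrivial subquotient} if some connected $\phi_t$-stable algebraic subgroup of $E$ has a $t$-equivariant homomorphism onto a non-zero $t$-module defined over $k$.
\end{enumerate}
For $k=\Fbar$ we just say \emph{special} and \emph{isotrivial}.
\end{defn}

Cosets of connected algebraic subgroups are special, with $m=0$.

\begin{mainthm}[see Section~\ref{sec:proof}]
Let $E$ be a $t$-module over $K_0$, and let $0\ne a\in\FF_p[t]$ satisfy $d\phi_a=0$. Let $\Gamma\subseteq E(K_0^{\sep})$ be a submodule for which $\nu=[\Gamma:\phi_a\Gamma]$ is finite, and let $V\subseteq E$ be a closed subvariety over $\bar K_0$.
\begin{enumerate}
\item Every irreducible component of the Zariski closure of $V\cap\Gamma$ is special.
\item If $E$ has no isotrivial subquotient, then $V\cap\Gamma$ is a union of at most $c\,\nu^{c}$ cosets of subgroups of $\Gamma$. The constant $c$ depends only on $K_0$, $E$, $a$ and a bound for the degrees of equations defining $V$.
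\end{enumerate}
\end{mainthm}

If $\Gamma$ has $r$ generators, then $\nu\le p^{r\deg a}$, so the bound in (2) is exponential in $r$ and otherwise independent of $\Gamma$. The same bound holds for the module of all $x$ with $\phi_b(x)\in\Gamma$ for some $b$ prime to $a$. This is the generality of Hrushovski's theorem. As there, inseparable division points are not covered. Our constant $c$ is not effective. We do not treat generic characteristic, for which see \cite{Gh1,GT}.

\medskip

The proof starts, as in \cite{AV,Bui,Hru}, by passing to a generic point of the subvariety which is, up to translation, infinitely $\phi_a$-divisible. The hyperderivatives of such a point are algebraic over its coordinates. Unlike those in \cite{Mau}, they are taken in the base field and not with respect to $t$.

Pillay and Ziegler \cite{PZ} found a jet space argument which applies when these hyperderivatives have bounded degree of inseparability. This holds for ordinary semiabelian varieties, but not for $t$-modules in general (Example~\ref{ex:thin}, and compare \cite{BK}). Our main new step, Proposition~\ref{prop:bounded}, shows that it does hold after division by the scheme-theoretic stabilizer. A related boundedness statement for abelian varieties was obtained by R\"ossler \cite{Ro2} from semistable sheaves; see \cite{Ro1,Zie} for other proofs of Hrushovski's theorem. We then use the jet argument of \cite{PZ}, followed by a count of pole orders which turns the birational descent it provides into an additive one. This is done in Section~\ref{sec:relations}. In Section~\ref{sec:motive}, the isotrivial subquotient is constructed from a direct limit of Frobenius twists of the $t$-motive. From model theory we need only ultrapowers.

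\section{Generalities}

\subsection{Additive polynomials}\label{subsec:additive}

For a field $F$ of characteristic $p$, let $F\{\tau\}$ be the ring of additive polynomials, where $\tau(X)=X^p$. For a matrix $f$ over this ring, $f^{(j)}$ is obtained by raising all coefficients to the $p^j$-th power, so that $\tau^jf=f^{(j)}\tau^j$. Left ideals of $F\{\tau\}$ are principal. Hence left modules have a rank, their torsion elements form a submodule, and submodules of free modules are free. If $F$ is perfect, finitely generated torsion-free modules are free.

The functor $G\mapsto\Hom(G,\Ga)$ is an exact anti-equivalence from closed subgroup schemes of powers of $\Ga$ to finitely generated left $F\{\tau\}$-modules \cite[IV, \S3, no.~6]{DG}. Finite group schemes correspond to torsion modules. Every quotient of $\Ga^N$ is a power of $\Ga$. Over a perfect field, every reduced connected subgroup of $\Ga^N$ is a power of $\Ga$ and a direct factor.

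\subsection{Base fields and hyperderivatives}\label{subsec:fields}

Let $K_1=\FF_p(\!(\pi)\!)^{\sep}$. We embed $K_0^{\sep}$ in $K_1$ by sending a separating transcendence basis of $K_0$ to algebraically independent Laurent series. The hyperderivatives $\hd n$ with respect to $\pi$ extend uniquely to $K_1$. The map
\[ T=\sum_{n\ge0}\eps^n\hd n:\ K_1\longrightarrow K_1[\![\eps]\!] \]
is a ring homomorphism with $T(\pi)=\pi+\eps$, and $\hd m\hd n=\binom{m+n}{n}\hd{m+n}$. We call a field or module \emph{differential} if it carries operators obeying these Leibniz and composition rules. An element is \emph{constant} if it is killed by all $\hd n$ with $n>0$. The constants of $K_1$ form the field $\Fbar$.

Let $K$ be the ultrapower of $K_1$ for a fixed non-principal ultrafilter on $\mathbb N$. A subset of $K^n$ is \emph{internal} if it is an ultraproduct of subsets of $K_1^n$. We will use \emph{saturation}: a decreasing sequence of non-empty internal sets has non-empty intersection. The letter $L$ always denotes an ultrapower of $K$, over any index set.

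The fields $K$ and $L$ are separably closed differential fields. In each of them, $1,\pi,\dots,\pi^{p^j-1}$ is a basis over the $p^j$-th powers, and the $p^j$-th powers are exactly the elements killed by $\hd n$ for $0<n<p^j$. The field of constants of $K$,
\[ k=\bigcap_j K^{p^j}, \]
is algebraically closed. Since $K$ is algebraically closed in $L$ and $\pi$ is a $p$-basis of both, the extension $L/K$ is regular. So the \emph{locus} of $x\in L^N$, that is, the $K$-variety with generic point $x$, is geometrically integral.

\begin{lem}\label{lem:descent}
Let $F$ be a differential field with constants $C$, and let $U$ be a $C$-vector space. Every differential $F$-subspace of $F\otimes_CU$ is spanned by elements of $U$. In any differential module over $F$, constants that are linearly independent over $C$ are so over $F$.
\end{lem}

\begin{proof}
Fix a basis of $U$. The subspace is spanned by its non-zero vectors of minimal support. Scale such a vector so that one coordinate is $1$. Its hyperderivatives of positive order then have smaller support, so they vanish. For the second claim, let $U$ be the space of constants of the module, and apply the first claim to the kernel of the natural map from $F\otimes_CU$.
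\end{proof}

\begin{lem}\label{lem:basis}
Every finite-dimensional differential module over $K$ has a basis of constants.
\end{lem}

\begin{proof}
Put $\Pi_j=\sum_{n<p^j}(-\pi)^n\hd n$. The image of $\Pi_j$ is killed by $\hd n$ for $0<n<p^j$. It spans the module, since $m=\sum_{n<p^j}\pi^n\Pi_j(\hd nm)$ for all $m$. (This is Cartier descent, cf.~\cite[\S5]{MvdP}.) Thus the bases killed by $\hd n$ for $0<n<p^j$ form a non-empty internal set for each $j$, and saturation applies.
\end{proof}

\begin{lem}\label{lem:specialize}
Let $E$ and $V\subseteq E$ be defined over $\bar K_0$. If $V$ is $k$-special over $\bar K$, then it is special over $\bar K_0$. If $E$ has a $k$-isotrivial subquotient over $\bar K$, then it has an isotrivial subquotient over $\bar K_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:descent}, $K_1$ and $k$ are linearly disjoint over $\Fbar$. Hence $\bar K_0$ and $k$ are algebraically independent over the algebraically closed field $\Fbar$, and so they are linearly disjoint as well.

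Fix the number and the degrees of all polynomials occurring in the data of Definition~\ref{def:special}. Let $u$ be the vector of those coefficients that are required to lie in $k$. The vectors that can be completed to valid data form a constructible set $Y$ over $\bar K_0$, and $u\in Y$. So $Y$ contains a dense open subset of the locus of $u$ over $\bar K_0$. By linear disjointness this locus is defined over $\Fbar$. Therefore $Y$ has an $\Fbar$-point, and the remaining data for this point can be found over $\bar K_0$.
\end{proof}

\section{Algebraic relations for thin points}\label{sec:relations}

No $t$-module appears in this section. For $x\in L^N$, let $\cA(x)\subseteq L$ be the $K\{\tau\}$-module generated by $1$ and all $\hd nx_i$ with $n\ge0$. It is stable under all $\hd n$. We call $x$ \emph{additively thin} if
\[ \cA(x)\Big/\Bigl(K+\sum_iK\{\tau\}x_i\Bigr) \]
is a torsion module. In this case $\cA(x)/K$ has rank at most $N$.

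\begin{thm}\label{thm:thin}
The locus $V$ of an additively thin point $x\in L^N$ is $k$-special. If $V$ is not a coset of an algebraic subgroup, then $\cA(x)$ contains a constant that does not lie in $K$.
\end{thm}

We prove this in four steps.

\subsection{Dividing by the stabilizer}

Let $\Sigma\subseteq\Ga^N$ be the scheme-theoretic stabilizer of $V$, and let $h:\Ga^N\to\Ga^N/\Sigma\cong\Ga^{N'}$ be the quotient map. Both are defined over $K$. Put
\[ y=h(x),\qquad W=V/\Sigma,\qquad \cB=\cA(y)\subseteq\cA(x). \]
Then $W$ is the locus of $y$, and its scheme-theoretic stabilizer is trivial. Let $I(W)\subseteq K[Y_1,\dots,Y_{N'}]$ be its ideal, and write $P_i=\partial P/\partial Y_i$. Since the stabilizer has trivial Lie algebra,
\begin{equation}\label{eq:nofield}
 c\in\bar K^{N'},\quad \sum_ic_iP_i(y)=0\ \text{ for all }P\in I(W)\qquad\Longrightarrow\qquad c=0 .
\end{equation}
Applying $\hd n$ with $n\ge1$ to the equation $P(y)=0$ gives
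\begin{equation}\label{eq:key}
 \sum_iP_i(y)\,\hd ny_i\ \in\ K\bigl[y,\hd1y,\dots,\hd{n-1}y\bigr]\qquad\text{for all }P\in I(W).
\end{equation}

\begin{lem}\label{lem:ythin}
The point $y$ is additively thin.
\end{lem}

\begin{proof}
Let $F$ be the algebraic closure of $K(y)$ in $\bar L$, and let $\Sigma^\circ$ be the reduced identity component of $\Sigma_{\bar K}$. The locus of $x$ over $F$ is the coset $x+\Sigma^\circ$.

We first show by induction on $n\geq 1$ that $w=\hd ny$ has coordinates in $F$. As $x$ is additively thin, there are relations $f_i(w_i)=g_i(x)+c_i$ with $0\ne f_i\in K\{\tau\}$, additive polynomials $g_i$ over $K$, and $c_i\in K$. Consider the $\bar K$-group
\[ G=\{(X,Y)\mid X\in\Sigma^\circ,\ f_i(Y_i)=g_i(X)\text{ for all }i\}, \]
which is finite over $\Sigma^\circ$. The coset $(x,w)+G$ is defined over $F$. It contains the locus of $(x,w)$ over $F$ and has the same dimension, so this locus is one of its components. Consequently, the locus of $w$ over $F$ is a coset of a connected subgroup $G'\subseteq\Ga^{N'}$ defined over $\bar K$.

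By \eqref{eq:key} and the induction hypothesis, each linear form $\sum_iP_i(y)Y_i$ takes a value in $F$ at $w$. It therefore takes a single value on the locus of $w$ over $F$, and vanishes on $G'(\bar K)$. Now \eqref{eq:nofield} gives $G'=0$, that is, $w\in F^{N'}$.

Let $m\in\cB$, and write $f(m)=g(x)+c$ with $f\ne0$ as above. Then $g(x)\in F$, so $g$ vanishes on $\Sigma^\circ$. The group scheme $g(\Sigma)$ is thus finite, and it is killed by some non-zero $f'\in K\{\tau\}$. Hence $f'g$ factors through $h$, and $f'f(m)\in K+\sum_iK\{\tau\}y_i$.
\end{proof}

\subsection{Bounded inseparability}

Let $\Omega$ be the separable closure of $\bar K(y)$ in $\bar L$. By Lemma~\ref{lem:ythin}, every element of $\cB$ has a $p^e$-th power in $\Omega$ for some $e$. In fact, one exponent works for all of them.

\begin{prop}\label{prop:bounded}
There is $e_0\ge0$ such that $\cB\subseteq\Omega^{1/p^{e_0}}$.
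\end{prop}

\begin{proof}
Let $d$ be the universal derivation of $\Omega$ over $\bar K$. Since $\Omega$ is separable algebraic over a finitely generated extension of $\bar K$, we have $\ker d=\Omega^p$ and $\bigcap_e\Omega^{p^e}=\bar K$.

We claim that the $\bar K$-span of $d(\cB\cap\Omega)$ has dimension at most $N$. Any $m_0,\dots,m_N\in\cB\cap\Omega$ satisfy a relation $\sum_if_i(m_i)\in K$ in which not all $f_i\in K\{\tau\}$ are zero. Write $f_i=\tau^bg_i$ in $\bar K\{\tau\}$ with $b$ maximal. Then $\sum_ig_i(m_i)\in\bar K$, and applying $d$ gives a non-trivial $\bar K$-linear relation among the $dm_i$. This proves the claim.

Let $\omega_1,\dots,\omega_s$ be a $\bar K$-basis of this span. Let $R_e\subseteq\Omega^s$ be the $\Omega$-span of the linear relations among the $\omega_l$ with coefficients in $\Omega^{p^e}$. The $R_e$ decrease, so they are all equal from some index $e_0$ on. The reduced echelon basis of $R_{e_0}$ then has entries in every $\Omega^{p^e}$, hence in $\bar K$, and it consists of relations. So $R_{e_0}=0$. Thus the $\omega_l$ are linearly independent over $\Omega^{p^e}$ for all $e\ge e_0$.

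We show by induction on $n\ge 1$ that $w=\hd ny$ has coordinates in $\Omega^{1/p^{e_0}}$. Let $e\ge 0$ be minimal such that all $w_i^{p^e}$ lie in $\Omega$, and suppose that $e>e_0$. Raising \eqref{eq:key} to the $p^e$-th power and using the induction hypothesis, we get
\[ \sum_iP_i(y)^{p^e}w_i^{p^e}\in\Omega^p . \]
Write $d(w_i^{p^e})=\sum_lc_{il}^{p^e}\omega_l$ with $c_{il}\in\bar K$. Applying $d$ yields
\[ \sum_l\Bigl(\sum_ic_{il}P_i(y)\Bigr)^{p^e}\omega_l=0\qquad\text{for all }P\in I(W). \]
Each inner sum must vanish, so all $c_{il}$ are zero by \eqref{eq:nofield}. Then all $w_i^{p^e}$ lie in $\Omega^p$, contrary to the minimality of $e$.
\end{proof}

\subsection{Jets}

Let $L_1=K(\cB)$, a differential subfield of $L$, and let $C$ be its field of constants. By Lemma~\ref{lem:descent}, $K\otimes_kC$ embeds in $L_1$. We denote its fraction field by $KC$. The next proof adapts the argument of Pillay and Ziegler \cite{PZ}.

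\begin{prop}\label{prop:jets}
There is $b\ge0$ such that $y_i^{p^b}\in KC$ for all $i$.
\end{prop}

\begin{proof}
Give $L_1\otimes_KL_1$ the hyperderivatives defined by $T\otimes T$. The kernel $J$ of the multiplication map to $L_1$ is a differential ideal, and so are its powers. The map
\[ \delta:\cB\to J,\qquad m\mapsto1\otimes m-m\otimes1, \]
is $K\{\tau\}$-linear, kills $K$, and commutes with all $\hd n$.

\emph{The image of $\delta(\cB)$ modulo any power $J^D$ is finite-dimensional over $K$.} Take $m_0,\dots,m_N\in\cB$ and a non-trivial relation $\sum_if_i(m_i)=c\in K$, and let $\tau^j$ be the lowest power of $\tau$ that occurs. Expand $c$ and all coefficients in the basis $1,\pi,\dots,\pi^{p^j-1}$ of $K$ over $K^{p^j}$. This basis is independent over $L^{p^j}$, so each component is again a relation. Taking the $p^j$-th root of a component in which $\tau^j$ occurs, we see that the $m_i$ are $K$-linearly dependent modulo $K+K\cdot\tau\cB$. Hence $\cB/K\cdot\tau\cB$ is finite-dimensional. By iteration, so is $\cB/K\cdot\tau^l\cB$ for every $l$. The claim follows because $\delta(K\cdot\tau^l\cB)\subseteq J^{p^l}$.

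\emph{The subring $L_1\otimes_KK[y]$ meets $\bigcap_DJ^D$ only in $0$.} By Proposition~\ref{prop:bounded}, $L_1$ lies in $\Omega'=\Omega^{1/p^{e_0}}$. This field has a finite separating transcendence basis $s_1,\dots,s_g$ over $\bar K$, where $g=\dim W$. Taylor expansion gives a $\bar K$-embedding $\vartheta:\Omega'\to\Omega'[\![u_1,\dots,u_g]\!]$ with $\vartheta(s_i)=s_i+u_i$ which is the identity modulo $(u)$. The homomorphism
\[ L_1\otimes_KL_1\to\Omega'[\![u]\!],\qquad m\otimes m'\mapsto m\,\vartheta(m'), \]
sends $J$ into $(u)$, so it suffices to show that it is injective on $L_1\otimes_KK[y]$. The same formula defines a map on the larger ring $\Omega'\otimes_KK[y]$, which is an affine domain of dimension $g$ over $\Omega'$. Its image has transcendence degree $g$ over $\Omega'$, since the $s_i+u_i$ are algebraic over $\bar K(\vartheta(y))$. So the kernel is zero.

Now choose $D_0$ such that $W$ is defined by equations of degree at most $D_0$. Let $L_1$ act through the first tensor factor. A polynomial $Q\in L_1[Y]$ vanishes on the translate $W-y$ exactly when $Q(\delta y)=0$ in $L_1\otimes_KK[y]$. By the second claim and finite dimensionality, there is $D$ such that
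\begin{equation}\label{eq:jet}
 Q\text{ vanishes on }W-y\iff Q(\delta y)\in J^D\qquad(\deg Q\le D_0).
\end{equation}

Let $R$ be the $K$-subalgebra of $(L_1\otimes_KL_1)/J^D$ generated by the image of $\delta(\cB)$. It is a differential module, and it is finite-dimensional by the first claim. By Lemma~\ref{lem:basis} it has a basis of constants. By Lemma~\ref{lem:descent}, the space of $L_1$-linear relations among these constants is defined over $C$. Each monomial in $\delta y$ is a $K$-linear combination of them modulo $J^D$. Therefore the space of polynomials $Q$ satisfying the conditions in \eqref{eq:jet} is defined over $KC$.

For every automorphism $\rho$ of $\bar L$ over $KC$, it follows that $W-\rho(y)=W-y$. As $W$ has trivial stabilizer, $\rho(y)=y$. So the coordinates of $y$ are purely inseparable over $KC$.
\end{proof}

\subsection{Poles}

\begin{prop}\label{prop:poles}
We have $\cB\cap KC\subseteq K\otimes_kC$.
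\end{prop}

\begin{proof}
Let $m\in\cB\cap KC$. Choose a finitely generated subextension $C_1$ of $C/k$ such that $m$ lies in the fraction field of $S=K\otimes_kC_1$. This ring is a localization of a smooth $K$-algebra, so it is a normal Noetherian domain. By Lemma~\ref{lem:descent}, a non-zero differential ideal of $S$ contains a non-zero element of $C_1$, and hence equals $S$.

Suppose that $m\notin S$. Then $m$ has a pole of some order $r\ge1$ at a prime $\mathfrak p$ of height one. The valuation ring $\cO=S_{\mathfrak p}$ satisfies $T(\cO)\subseteq\cO[\![\eps]\!]$, but its maximal ideal $(\varpi)$ is not differential. So there is a least $s\ge1$ for which $\hd s\varpi$ is a unit, and
\[ T(\varpi)=\varpi\alpha+\eps^s\beta\qquad\text{with }\alpha,\beta\in\cO[\![\eps]\!]^\times. \]
Writing $m=m_0\varpi^{-r}$ with $m_0\in\cO^\times$, we obtain
\[ T(m)=T(m_0)\sum_{j\ge0}\binom{-r}{j}(\varpi\alpha)^{-r-j}\beta^j\eps^{sj}. \]
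Hence $\hd{sj}m$ has a pole of order exactly $r+j$ whenever $\binom{-r}{j}\not\equiv0\pmod p$. By Lucas' theorem, this holds for every $j=p^l>r$.

The numbers $r+p^l$ so obtained are distinct and have the same $p$-adic valuation. So the quotient of two different ones is never a power of $p$. A non-zero element of $K\{\tau\}$ multiplies pole orders by a power of $p$. It follows that the infinitely many elements $\hd{sp^l}m\in\cB$ are $K\{\tau\}$-linearly independent modulo $K$. This is impossible, since $\cB/K$ has finite rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
By Propositions~\ref{prop:jets} and~\ref{prop:poles}, the $y_i^{p^b}$ lie in $K\otimes_kC$. Together with their hyperderivatives, they span a finite-dimensional differential $K$-subspace of $\cB\cap(K\otimes_kC)$. By Lemma~\ref{lem:descent}, this subspace is spanned by constants $v_1,\dots,v_r$. Thus
\[ \tau^b(y)=\lambda_0(v) \]
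for a linear map $\lambda_0$ over $K$. Let $V_0$ be the locus of $v$ over $k$. By linear disjointness, it is also the locus of $v$ over $K$. Choose $v^0\in V_0(k)$, and let $H_0\cong\Ga^m$ be the connected $k$-subgroup generated by $V_0-v^0$.

By Lemma~\ref{lem:ythin}, followed by an application of $\tau^b$, there are relations $f_j(v_j)=g_j(\lambda_0(v))+c_j$ with $0\ne f_j\in K\{\tau\}$, additive $g_j$, and $c_j\in K$. They hold on $V_0$, so the same relations without the $c_j$ hold on $H_0$. Therefore $\lambda=\lambda_0|_{H_0}$ has finite kernel. In particular it is a closed map, and
\[ V=(\tau^bh)^{-1}\bigl(\lambda_0(v^0)+\lambda(V_0-v^0)\bigr) \]
as sets. So $V$ is $k$-special.

If all $v_j$ lie in $K$, then $W$ is a point and $V$ is a coset.
\end{proof}

\section{Divisible points and isotrivial subquotients}\label{sec:motive}

In this section, $E=\Ga^N$ is a $t$-module over $K$, and $\psi=\phi_a$ is an isogeny with $d\psi=0$. Then $\psi=\alpha\tau$ for an isogeny $\alpha\in\Mat_{N\times N}(K\{\tau\})$. For $F=K$ or $F=L$ we put
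\[ E^\sharp(F)=\bigcap_{j\ge0}\psi^jE(F). \]

Let $M_j=K\{\tau\}^{1\times N}$, with $t$ acting by $m\mapsto m\phi_t^{(j)}$. This is the $t$-motive of the twist $E^{(j)}=(\Ga^N,\phi_t^{(j)})$. From $\phi_t\psi=\psi\phi_t$ we get $\phi_t\alpha=\alpha\phi_t^{(1)}$. Hence the maps
\[ M_j\to M_{j+1},\qquad m\mapsto m\alpha^{(j)}, \]
commute with $t$. They are injective with torsion cokernel, because $\alpha$ is an isogeny. We set
\[ \cM=\varinjlim_jM_j . \]
This $K\{\tau\}$-module has rank $N$, and $\cM/M_0$ is torsion.

For $p^j>n$, let $\hd n$ act on $M_j$ coefficient-wise. The coefficients of $\alpha^{(j)}$ and $\phi_t^{(j)}$ are $p^j$-th powers, so this is compatible with the transition maps and with $t$. Thus $\cM$ becomes a differential module. As in $L$, the operator $\hd n\tau$ equals $\tau\hd{n/p}$ if $p\mid n$, and is zero otherwise. In particular, $\tau$ maps constants to constants in every differential subquotient of $\cM$.

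\begin{lem}\label{lem:eval}
Let $x\in E^\sharp(L)$. The evaluation map $M_0\to L$, $m\mapsto m(x)$, extends to a homomorphism $\cM\to L$ of differential $K\{\tau\}$-modules. Consequently, $x$ is additively thin.
\end{lem}

\begin{proof}
The fibres of $\psi$ are finite. By K\"onig's lemma there are points $\xi_j\in E(L)$ with $\xi_0=x$ and $\psi(\xi_{j+1})=\xi_j$. The points $z_j=\tau^j(\xi_j)$ satisfy $z_j=\alpha^{(j)}(z_{j+1})$, so the maps $M_j\ni m\mapsto m(z_j)$ are compatible. The coordinates of $z_j$ are $p^j$-th powers, so $\hd n(m(z_j))=(\hd nm)(z_j)$ for $n<p^j$. This gives the homomorphism. Its image contains all $\hd nx_i$, and $\cM/M_0$ is torsion, which proves the last claim.
\end{proof}

\begin{thm}\label{thm:sharp}
The locus $V$ of any $x\in E^\sharp(L)$ is $k$-special. If $E$ has no $k$-isotrivial subquotient over $\bar K$, then $V$ is a coset of an algebraic subgroup.
\end{thm}

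\begin{proof}
The first claim follows from Lemma~\ref{lem:eval} and Theorem~\ref{thm:thin}. Suppose that $V$ is not a coset. We will construct a $k$-isotrivial subquotient. Until the last paragraph of the proof, submodules and quotients are taken among differential $K\{\tau\}$-modules, without reference to $t$.

Let $\one$ denote $K\{\tau\}=K\otimes_kk\{\tau\}$ with coefficient-wise hyperderivatives. A non-zero constant in a torsion-free subquotient of $\cM$ generates a copy of $\one$. By Lemma~\ref{lem:descent}, every non-zero submodule of $\one$ contains a copy of $\one$.

Call a module \emph{moving} if it has no subquotient isomorphic to $\one$. Torsion modules are moving. The moving modules are closed under submodules and quotients, and under extensions by the last remark about $\one$. They are closed under directed unions, since $\one$ has a single generator. So $\cM$ has a largest moving submodule $\cN$. It is stable under $t$, because $t\cN$ is a quotient of $\cN$. The module $\cM/\cN$ has no non-zero moving submodule, and in particular it is torsion-free.

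By Theorem~\ref{thm:thin} and Lemma~\ref{lem:eval}, the image of $\cM$ in $L/K$ contains a non-zero constant. The module $L/K$ is torsion-free, as $K$ is algebraically closed in $L$. Hence $\cM$ is not moving, and $\cM/\cN\ne0$. Choose a non-zero submodule of $\cM/\cN$ of minimal rank. It is not moving, so one of its submodules maps onto $\one$. The kernel of this map has smaller rank, and is therefore zero. Thus $\cM/\cN$ contains a non-zero constant $u$.

The module $U=k\{\tau\}[t]\cdot u$ consists of constants, so $K\otimes_kU$ embeds in $\cM/\cN$ by Lemma~\ref{lem:descent}. If $u$ comes from $M_j$, then $K\otimes_kU$ lies in the image of $M_j$. It is therefore finitely generated over $K\{\tau\}$. So $U$ is finitely generated and torsion-free over $k\{\tau\}$, hence free. This means that $U$ is the $t$-motive of a non-zero $t$-module $E_0$ over $k$. By Section~\ref{subsec:additive}, the image of $M_j$ corresponds to a $t$-stable subgroup scheme $G\subseteq E^{(j)}$, and the inclusion of $K\otimes_kU$ corresponds to a $t$-equivariant surjection $G\to(E_0)_K$. The isogeny $\tau^j:E\to E^{(j)}$ is $t$-equivariant. Over $\bar K$, the reduced identity component of the preimage of $G$ is then a $\phi_t$-stable subgroup of $E$ that maps onto $E_0$.
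\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Put $\psi=\phi_a$. Since $\psi^i$ maps $\Gamma/\psi\Gamma$ onto $\psi^i\Gamma/\psi^{i+1}\Gamma$, we have
\begin{equation}\label{eq:index}
 [\Gamma:\psi^j\Gamma]\le\nu^j\qquad\text{for all }j\ge 0.
\end{equation}

\subsection{Reduction to the case of an isogeny}

The images $\psi^j(E)$ are equal to a fixed connected $\phi_t$-stable subgroup $E_1$ from some index $j_0$ on. After a finite extension of $K_0$, we have $E_1\cong\Ga^{N_1}$. The restriction of $\psi$ to $E_1$ is an isogeny with zero differential. The set $V\cap\Gamma$ is the union of at most $\nu^{j_0}$ sets
\[ \gamma+\bigl((V-\gamma)\cap\psi^{j_0}\Gamma\bigr),\qquad\gamma\in\Gamma. \]
Here $\psi^{j_0}\Gamma\subseteq E_1(K_0^{\sep})$, and the varieties $(V-\gamma)\cap E_1$ have equations of bounded degree. As $E_1$ is a direct factor of the algebraic group $E$ over $\bar K_0$, translates of its special subvarieties are special in $E$. An isotrivial subquotient of $E_1$ is one of $E$.

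We may therefore assume that $\psi$ is an isogeny of $E$. We now choose the fields $K_0^{\sep}\subseteq K_1\subseteq K$ as in Section~\ref{subsec:fields}.

\subsection{Generic points}

Let $Z\subseteq E(K)$ be Zariski dense in an irreducible variety $Y$. Choose an ultrafilter on $Z$ that contains $Z\setminus Y'$ for every proper closed subset $Y'\subsetneq Y$, and let $L$ be the corresponding ultrapower of $K$. The inclusion $Z\to E(K)$ defines a point $x_Z\in E(L)$, and the locus of $x_Z$ is $Y$.

\begin{proof}[Proof of part (1)]
Let $Y$ be an irreducible component of the closure of $V\cap\Gamma$. Then $Z=Y\cap\Gamma$ is dense in $Y$. By \eqref{eq:index}, for each $j$ the ultrafilter is concentrated on a single coset $\gamma_j+\psi^j\Gamma$, and these cosets are nested. Hence $x_Z\in\gamma_j+\psi^jE(L)$ for all $j$.

By saturation, there is $\gamma\in\bigcap_j\bigl(\gamma_j+\psi^jE(K)\bigr)$. Then $x_Z-\gamma\in E^\sharp(L)$. By Theorem~\ref{thm:sharp}, $Y-\gamma$ is $k$-special, and so is $Y$. By Lemma~\ref{lem:specialize}, $Y$ is special.
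\end{proof}

\subsection{Uniformity}

\begin{prop}\label{prop:uniform}
Assume that $E$ has no isotrivial subquotient. For every $D$ there is $j$ with the following property. If $V\subseteq E$ is defined over $\bar K_1$ by equations of degree at most $D$, and $\gamma\in E(K_1)$, then $V\cap(\gamma+\psi^jE(K_1))$ is covered by at most $j$ cosets of algebraic subgroups, each coset being contained in $V$.
\end{prop}

\begin{proof}
Suppose that there is a counterexample $(V_j,\gamma_j)$ for each $j\in\mathbb N$. The degrees of the equations are bounded, and hence we can bound their number. So the ultraproduct is a variety $V$ over the ultrapower of $\bar K_1$, together with a point $\gamma\in E(K)$.

Let $Y_1,\dots,Y_n$ be the irreducible components of the Zariski closure of $V\cap(\gamma+E^\sharp(K))$. For $Z=Y_i\cap(\gamma+E^\sharp(K))$ we have $x_Z-\gamma\in E^\sharp(L)$. By Lemma~\ref{lem:specialize}, $E$ has no $k$-isotrivial subquotient. So Theorem~\ref{thm:sharp} shows that each $Y_i$ is a coset.

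The internal sets
\[ \Bigl(V\setminus\bigcup_iY_i\Bigr)\cap\bigl(\gamma+\psi^lE(K)\bigr),\qquad l\ge0, \]
decrease and have empty intersection. By saturation, the set is empty for some $l$. By \L o\'s's theorem, there are infinitely many $j$ such that $V_j\cap(\gamma_j+\psi^lE(K_1))$ is covered by $n$ cosets contained in $V_j$. For $j\ge\max(l,n)$, this contradicts the choice of $(V_j,\gamma_j)$.
\end{proof}

\begin{proof}[Proof of part (2)]
Take $j$ as in Proposition~\ref{prop:uniform}, and apply that proposition to representatives $\gamma$ of $\Gamma/\psi^j\Gamma$. By \eqref{eq:index}, $V\cap\Gamma$ is covered by at most $j\nu^j$ cosets $\xi+H\subseteq V$ of algebraic subgroups $H$. Each non-empty set $(\xi+H)\cap\Gamma$ is a coset of $H\cap\Gamma$.
\end{proof}

\section{Examples}

\begin{exmp}\label{ex:frob}
Let $K_0=\FF_p(\theta)$ and $E=\Ga^2$ with $\phi_t=\tau$. Let $\Gamma$ be generated by $(\theta,\theta^{p+1})$. The curve $Y=X^{p+1}$ contains the infinitely many points $\phi_{t^n}(\theta,\theta^{p+1})$, and it is not a coset. So special subvarieties other than cosets occur in part (1), and the hypothesis in part (2) cannot be dropped.
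\end{exmp}

\begin{exmp}
Call a $t$-module \emph{simple} if it has no connected $\phi_t$-stable algebraic subgroups over $\bar K_0$ other than $0$ and itself. A simple $t$-module satisfies the hypothesis of part (2) unless it has an isogeny onto a $t$-module over $\Fbar$.

The hypothesis also holds for a product $D_1\times\dots\times D_N$ of Drinfeld modules of special characteristics, if no $D_i$ is isogenous to a Drinfeld module over $\Fbar$. Indeed, a non-zero $t$-module over $\Fbar$ has a non-zero quotient which is simple over $\Fbar$, and this quotient stays simple over $\bar K_0$ by specialization. Filtering by partial products shows that a simple subquotient of the product is isogenous to one of the $D_i$. For equal factors we recover Theorem~\ref{thm:ghioca}, now with a uniform bound on the number of cosets.
\end{exmp}

\begin{exmp}\label{ex:thin}
Let $E=\Ga^2$ with $\psi(X,Y)=\phi_t(X,Y)=(X^{p^2},\,Y^p+\pi X^p)$, and let $(x,y)\in E^\sharp(L)$. Then $x$ is constant, and for every $j$
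\[ y\in\sum_{i<j}\pi^{p^i}x^{1/p^{i+1}}+L^{p^j}. \]
Hence $\hd{p^i}y=x^{1/p^{i+1}}$ for all $i$. If $x$ is transcendental over $K$, these hyperderivatives have unbounded degree of inseparability over $\bar K(x,y)$. So Proposition~\ref{prop:bounded} can fail before the stabilizer is divided out.
\end{exmp}

\end{document}
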